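\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\Rd}{\mathbb{R}^d}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ve}{\mathbf{e}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\head}[1]{\medskip\noindent\textit{#1}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{defin}{Definition}
\newtheorem{remk}{Remark}

\title[Near-critical first-passage percolation]{The Near-Critical Time Constant and Limit Shape in High Dimensional First-Passage Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
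Give each edge of $\Zd$ passage time $0$ with probability $p<p_c$, and $1$ otherwise. In the plane, Chayes, Chayes and Durrett showed that the time constant is comparable to the inverse of the correlation length $\xi=\xi(p)$. We prove that this relation fails in high dimensions. As $p\nearrow p_c$, the reciprocal of the time constant equals $\xi\,(\kappa\log\xi+O(\log\log\xi))$, where $\kappa=\min\{2,d-6\}$.

The result holds in every direction, and its leading term extends to a large class of weights. It is unconditional for the nearest-neighbor lattice with $d\ge11$ and for sufficiently spread-out lattices with $d\ge7$. As a corollary, the rescaled limit shape converges to a Euclidean ball whenever the lace expansion converges.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns \emph{first-passage percolation} on $\Zd$ when the edges of passage time zero almost percolate. If their density $p$ is below the critical probability $p_c$, the time needed to travel a long distance is asymptotically proportional to that distance. The constant of proportionality, the \emph{time constant}, tends to zero as $p\nearrow p_c$. It is a classical problem to find the rate at which it does so.

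For $d=2$ the answer has been known since 1986: the time constant is comparable to $1/\xi(p)$, where $\xi(p)$ is the correlation length \cite{CCD86}. An optimal path therefore pays a bounded amount for each correlation length it travels. On the triangular lattice it is also known that the limit shape becomes round near $p_c$ \cite{Y21}. These results rest on planar duality and, in the second case, on conformal invariance.

For $d\ge3$ the time constant and $1/\xi(p)$ have been compared up to logarithmic factors \cite{C91}. To our knowledge it has not been decided, in any such dimension, whether a logarithm is really present. We settle this in high dimensions. We obtain (a) the exact asymptotics of the time constant in terms of the correlation length, showing that there is precisely one logarithm and that its coefficient is different for $d=7$ and for $d\ge8$; and (b) the convergence of the rescaled limit shape to a Euclidean ball. As a tool we prove (c) an upper bound on the subcritical two-point function which has the critical prefactor and an asymptotically optimal exponential rate.

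Our starting point is an idea from the work of Chatterjee, Hanson and Sosoe \cite{CHS23}. Lowering $p$ by $h$ preserves a given open path of $N$ edges with probability $e^{-O(hN)}$. Thus bounds on chemical distances and bounds on subcritical connectivity can be converted into each other, and in high dimensions the conversion is sharp on the scale $N\approx\xi(p)^2$. We use it in both directions.

\subsection{The model and the main results}

Fix an integer $L\ge1$, and join $x,y\in\Zd$ by an edge when $0<\|x-y\|_1\le L$. This is the \emph{nearest-neighbor lattice} if $L=1$ and a \emph{spread-out lattice} otherwise. We write $\|x\|$ for the $\ell^\infty$ norm and $\jap{x}=\max\{\|x\|,1\}$. Under $\prob_p$ the edges are independently \emph{open} with probability $p$ and \emph{closed} otherwise. The event that $x$ and $y$ are joined by an open path is denoted by $\{x\lra y\}$, and $\tau_p(x)=\prob_p(0\lra x)$ is the \emph{two-point function}.

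\begin{defin}\label{def:highd}
We say that the lattice is \emph{high dimensional} if $d>6$ and there are $c,C>0$ with
\[c\jap{x}^{2-d}\le\tau_{p_c}(x)\le C\jap{x}^{2-d}\qquad\text{for all }x\in\Zd.\]
\end{defin}

This holds for $L=1$ and $d\ge11$ \cite{HS90,H08,FH17}, and for every $d>6$ once $L$ is large \cite{HHS03}.

\begin{defin}
For $0<p<p_c$, the \emph{inverse correlation norm} $m_p$ is the norm on $\Rd$ determined by
\[m_p(x)=-\lim_{n\to\infty}n^{-1}\log\tau_p(nx),\qquad x\in\Zd.\]
The \emph{correlation length} is $\xi(p)=1/m_p(\ve_1)$.
\end{defin}

In high dimensions $\xi(p)\asymp(p_c-p)^{-1/2}$, where $\asymp$ means that the ratio of the two sides stays between positive constants as $p\nearrow p_c$.

\begin{defin}
Let $G$ be a probability measure on $(0,\infty)$ with $\int e^{ct}\,G(dt)<\infty$ for some $c>0$, and let $t_*\ge0$ be the infimum of its support. Give the edges independent weights $t_e$ with law $p\delta_0+(1-p)G$. The \emph{passage time} $T(x,y)$ is the infimum of $\sum_{e\in\gamma}t_e$ over paths $\gamma$ from $x$ to $y$. The case $G=\delta_1$ is called \emph{Bernoulli}.
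\end{defin}

By the shape theorem \cite{CD81,K86} (see also \cite{ADH17}), for $p<p_c$ there is a norm $\mu_p$ on $\Rd$ such that
\begin{equation}\label{eq:shape}
T(0,x)=\mu_p(x)+o(\|x\|)\qquad\text{almost surely as }\|x\|\to\infty.
\end{equation}
We call $\mu_p$ the \emph{time constant} and $\{x:\mu_p(x)\le1\}$ the \emph{limit shape}. Throughout the paper,
\[\kappa=\min\{2,d-6\}.\]

Our main theorem determines the time constant near $p_c$.

\begin{thm}\label{thm:main}
In high dimensions, uniformly in $x\in\Rd\setminus\{0\}$,
\begin{equation}\label{eq:main1}
\lim_{p\nearrow p_c}\frac{\mu_p(x)\log\xi(p)}{m_p(x)}=\frac{t_*}{\kappa}.
\end{equation}
If $G$ has an atom at $t_*$, as in the Bernoulli case, then there is $C<\infty$ such that for all $x\ne0$ and all $p<p_c$ close enough to $p_c$,
\begin{equation}\label{eq:main2}
\left|\frac{t_*\,m_p(x)}{\mu_p(x)}-\kappa\log\xi(p)\right|\le C\log\log\xi(p).
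\end{equation}
\end{thm}

In particular, whenever $t_*>0$,
\[\mu_p(\ve_1)\asymp\frac{\sqrt{p_c-p}}{|\log(p_c-p)|}.\]

Here is a heuristic reading of the theorem in the Bernoulli case. A cluster of diameter $\xi$ has about $\xi^4$ neighboring vertices, and each begins an arm of length $\xi$ with probability about $\xi^{-2}$. So one closed edge should give access to $\xi^2$ other large clusters. However, only $\xi^{d-6}$ large clusters cross a box of side $\xi$, so the true number is $\xi^\kappa$. Each extends to distance $s\xi$ with probability about $e^{-s}$, and the best of them reaches $s\approx\kappa\log\xi$.

Our second result concerns the limit shape. It uses one more standard property of high dimensional percolation. Let $J(x)$ be the indicator that $\{0,x\}$ is an edge, and let $*$ denote convolution on $\Zd$.

\begin{defin}\label{def:lace}
We say that \emph{the lace expansion converges} if, for all $p<p_c$ near $p_c$, there are functions $\Pi_p:\Zd\to\mathbb R$, invariant under permutations and sign changes of the coordinates, such that
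\[\tau_p=\Pi_p+p\,\Pi_p*J*\tau_p\qquad\text{and}\qquad\sup_p\sum_x\jap{x}^{5/2}|\Pi_p(x)|<\infty.\]
\end{defin}

The proofs cited after Definition \ref{def:highd} provide such functions, with $|\Pi_p(x)|\le C\jap{x}^{-2(d-2)}$. See \cite{HHS03} for sufficiently spread-out lattices with $d>6$, and \cite{HS90,H08} for the nearest-neighbor lattice with $d$ large. The numerical conditions needed in the latter case were verified for $d\ge11$ in \cite{FH17}.

\begin{thm}\label{thm:round}
Suppose that the lattice is high dimensional, that the lace expansion converges, and that $t_*>0$. Then, in the Hausdorff metric,
\[\frac{t_*}{\kappa\,\xi(p)\log\xi(p)}\,\{x:\mu_p(x)\le1\}\longrightarrow\{x:\|x\|_2\le1\}\qquad\text{as }p\nearrow p_c.\]
\end{thm}

The relevant connections have length of order $\xi\log\xi$. At that distance, a wrong constant in the exponential decay rate costs a power of $\xi$ and changes the limit in \eqref{eq:main1}. Our third result gives the precision we need.

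\begin{thm}\label{thm:twopt}
In high dimensions there is $C<\infty$ such that, for all $p<p_c$ close enough to $p_c$, all $\eta\in[2/\log\xi(p),1]$, and all $x\in\Zd$,
\[\tau_p(x)\le C\eta^{1-d}\jap{x}^{2-d}e^{-(1-\eta)m_p(x)}.\]
\end{thm}

\begin{remk}
When $t_*=0$, Theorem \ref{thm:main} says only that $\mu_p=o(m_p/\log\xi(p))$. We do not study the order of $\mu_p$ in that case, nor do we identify the second-order term in \eqref{eq:main2}.
\end{remk}

\subsection{Earlier work related to our results}

\subsubsection{Two dimensions}
Kesten \cite{K86} proved, in every dimension, that the time constant is positive exactly when $p<p_c$. For Bernoulli weights on $\mathbb Z^2$, Chayes, Chayes and Durrett \cite{CCD86} proved
\begin{equation}\label{eq:CCD}
\mu_p(\ve_1)\asymp1/\xi(p).
\end{equation}
Yao \cite{Y21} used the near-critical scaling limit to show that on the triangular lattice the rescaled limit shape tends to a disk. Theorem \ref{thm:round} is the high dimensional counterpart of Yao's theorem, while Theorem \ref{thm:main} shows that \eqref{eq:CCD} is false in high dimensions.

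\subsubsection{Higher dimensions}
L.~Chayes \cite{C91} obtained a version of \eqref{eq:CCD} for $d\ge3$ up to logarithmic factors. A lower bound of order $1/(\xi\log\xi)$, with a non-optimal constant, requires only a first moment estimate. The best earlier upper bound that we know follows from recent work of Gu, Hutchcroft and Li \cite{GHL26}. For $d\ge9$, assuming an asymptotic formula for $\tau_{p_c}$, they show that chemical distances in the infinite cluster at $p_c+\eps$ are of order $\eps^{-1/2}$ per unit length. A fraction $O(\eps)$ of the edges of such a path are closed at $p_c-\eps$, which gives $\mu_p(\ve_1)\le C/\xi(p)$. Theorem \ref{thm:main} improves this bound by a logarithm and identifies the constant.

Much is known about the subcritical clusters themselves. Hara \cite{H90} determined the correlation length exponent, and Kozma and Nachmias \cite{KN11} the critical one-arm exponent. The near-critical one-arm probability was found in \cite{CHS23} and by Hutchcroft, Michta and Slade \cite{HMS23}. The latter paper also proves the bound of Theorem \ref{thm:twopt} with a small unspecified constant in place of $1-\eta$, and notes that the constant $1$ is impossible. Liu and Slade \cite{LS26} and Blanc-Renaudie \cite{B26} have since studied precise asymptotics of the near-critical two-point function. We claim no improvement on those results where they apply. We prove Theorem \ref{thm:twopt} because we need it for all $d>6$ under Definition \ref{def:highd} alone.

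Several other ingredients of our proofs are borrowed. Section \ref{sec:twopt} adapts the differential inequality of Aizenman and Newman \cite{AN84} to exponential weights like those of \cite{H90}, and extends a cluster from a point where it is locally sparse, as in \cite{KN11,CHS23}. Section \ref{sec:lower} is modeled on the count of spanning clusters in \cite{A97,CHS23}. Section \ref{sec:upper} uses the second moment method known from oriented percolation \cite{CD83} and directed polymers \cite{B89}. The kernel $\jap{x}^{4-d}$ which appears there also governs the capacity studied in \cite{ASS25}.

\subsection{Organization, standing assumption, and constants}

\head{Organization.} Section \ref{sec:prelim} collects known estimates. Theorem \ref{thm:twopt} is proved first, in Section \ref{sec:twopt}, since the later sections depend on that one. Sections \ref{sec:lower} and \ref{sec:upper} contain the lower and upper bounds of Theorem \ref{thm:main}. Theorem \ref{thm:round} is proved in Section \ref{sec:round}.

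\head{Standing assumption.} From now on the lattice is high dimensional, and $p<p_c$ is close enough to $p_c$. We abbreviate
\[\eps=p_c-p,\qquad\xi=\xi(p),\qquad\ell=\log\xi,\qquad m=m_p,\qquad\tau=\tau_p.\]

\head{Constants.} The letters $c,C$ denote positive constants whose values may change between occurrences. They may depend on the lattice and on $G$, but never on $p$ or on a direction. Since $\ell$ is large, a factor $\ell^C$ absorbs multiplicative constants.

\section{Notation and Preliminary Estimates}\label{sec:prelim}

All paths are self-avoiding. Let $B(x;r)=\{y\in\Zd:\|y-x\|\le r\}$ and $B(r)=B(0;r)$. A vertex $x$ has an \emph{arm to distance $r$} if $x\lra y$ for some $y$ with $\|y-x\|\ge r$, and $\pi_p(r)$ is the probability of this event. For $D\subseteq\Zd$, let $\tau^D_p(x,y)$ be the probability that $x$ and $y$ are joined by an open path with all its vertices in $D$. We refer to \cite{G99} for the FKG and BK inequalities and Russo's formula, and we write $\circ$ for disjoint occurrence.

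Set $g(x)=\jap{x}^{2-d}$ and $k(x)=\jap{x}^{4-d}$. Since $d>6$, we have the elementary bounds
\begin{equation}\label{eq:conv}
g*g\le Ck,\qquad(g*g*g)(x)\le C\jap{x}^{6-d}.
\end{equation}

\head{Near-critical estimates.} For $q\in[p_c/2,p_c]$, $r\ge1$ and $x\in\Zd$,
\begin{gather}
cr^{-2}e^{-Cr\sqrt{p_c-q}}\le\pi_q(r)\le Cr^{-2}e^{-cr\sqrt{p_c-q}},\label{eq:arm}\\
\tau_q(x)\le Cg(x)e^{-c\|x\|\sqrt{p_c-q}}.\label{eq:HMS}
\end{gather}
See \cite[Theorem 1]{CHS23} and \cite[Theorems 1.1 and 1.2]{HMS23}; the latter are stated for every range $L$. By the FKG inequality and the symmetry of the norm $m$,
\begin{equation}\label{eq:basic}
\tau(x)\le e^{-m(x)},\qquad\|x\|/\xi\le m(x)\le d\|x\|/\xi.
\end{equation}
Together these estimates give $\xi\asymp\eps^{-1/2}$.

\head{Sprinkling.} For $q'\le q<1$ we have the standard inequality
\begin{equation}\label{eq:sprinkle}
\tau_q\le\tau_{q'}+\frac{q-q'}{1-q'}\,\tau_{q'}*J*\tau_q.
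\end{equation}
To see it, realize $\prob_q$ as the union of $\prob_{q'}$ and an independent percolation of density $(q-q')/(1-q')$. Split a path at its first edge which is not $q'$-open and apply the BK inequality. Taking $(q',q)=(p,p_c)$ and using \eqref{eq:conv}, we find $c_0\in(0,1)$ with
\begin{equation}\label{eq:inside}
\tau(x)\ge cg(x)\qquad\text{for }x\in B(c_0\xi).
\end{equation}
By \eqref{eq:HMS} and \eqref{eq:inside}, the susceptibility $\chi=\sum_x\tau(x)$ satisfies $\chi\asymp\xi^2$. The tree-graph bound of \cite{AN84} (see \cite[Section 6.3]{G99}) then gives
\begin{equation}\label{eq:volume}
\prob_p(\text{the cluster of $0$ has at least $N$ vertices})\le Ce^{-cN/\xi^4}.
\end{equation}

\head{Exponential weights.} Define
\[W_p=\{\lambda\in\Rd:\lambda\cdot x\le m_p(x)\text{ for all }x\},\qquad\chi_p(\lambda)=\sum_x\tau_p(x)e^{\lambda\cdot x}.\]
The set $W_p$ is the unit ball of the norm dual to $m_p$, so $m_p(x)=\max_{\lambda\in W_p}\lambda\cdot x$. By \eqref{eq:HMS} and \eqref{eq:basic}, we can fix $C_0>1$ such that $p_-:=p_c-C_0\eps$ satisfies
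\begin{equation}\label{eq:pminus}
\tau_{p_-}(x)e^{2|\lambda\cdot x|}\le Cg(x)e^{-\|x\|/\xi}\qquad\text{for all }\lambda\in W_p,\ x\in\Zd.
\end{equation}

\head{Lengths of open paths.} Let $E$ be the event that some member of a given family of paths, each with at most $N$ edges, is open. Retaining each open edge independently with probability $q'/q$ shows that
\begin{equation}\label{eq:thin}
\prob_{q'}(E)\ge(q'/q)^N\,\prob_q(E)\qquad\text{for }q'\le q.
\end{equation}
The next lemma records two chemical distance bounds in the form we need. The proofs follow \cite[Sections 5 and 6]{CHS23}.

\begin{lem}\label{lem:length}
For all $r\ge1$ and all integers $N\ge1$,
\begin{align}
\prob_p(\text{an open path of at most $N$ edges joins $0$ to some $y$ with $\|y\|\ge r$})&\le Ce^{-cr^2/N},\label{eq:short}\\
\prob_p(\text{an open path of $N$ edges starts at $0$})&\le Ce^{-cN/\xi^2}.\label{eq:long}
\end{align}
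\end{lem}

\begin{proof}
For \eqref{eq:short} we may assume $r\le LN$ and replace $p$ by $p_c$. Let $q'=p_c-(\theta r/N)^2$, with $\theta$ small enough that $q'\ge p_c/2$. By \eqref{eq:thin} and \eqref{eq:arm}, the probability is at most
\[(p_c/q')^N\pi_{q'}(r)\le C\exp\big((C\theta^2-c\theta)r^2/N\big).\]
Now take $\theta$ to be a small constant.

On the event in \eqref{eq:long}, there are at least $\binom Nj$ sequences $(z_1,\dots,z_j)$ for which $\{0\lra z_1\}\circ\dots\circ\{z_{j-1}\lra z_j\}$ occurs. By the BK and Markov inequalities, its probability is at most $\chi^j/\binom Nj\le(j\chi/N)^j$. Take $j=\lfloor N/(e\chi)\rfloor$; the bound is trivial if this is zero.
\end{proof}

We will apply \eqref{eq:short} with $N$ equal to
\begin{equation}\label{eq:M}
M=\lfloor\xi^2/\ell^4\rfloor.
\end{equation}
For $r$ of order $\xi$ the bound is then $Ce^{-c\ell^4}$, which is smaller than any power of $\xi$.

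\section{Two-point bound with the correct exponential rate}\label{sec:twopt}

The main estimate of this section is the following.

\begin{prop}\label{prop:tilt}
For all $\eta\in[1/\ell,1]$ and $\lambda\in(1-\eta)W_p$, we have $\chi_p(\lambda)\le C\xi^2/\eta$.
\end{prop}

Summing \eqref{eq:basic} gives only $C(\xi/\eta)^d$. We will show that if the proposition failed, then this crude bound would be violated at a slightly larger parameter.

\subsection{Two auxiliary estimates}

We first control the dependence of $m_p$ on $p$.

\begin{lem}\label{lem:stable}
For $p\le q<p_c$ we have $m_p\le\big(1+C(q-p)\xi(q)^2\big)m_q$.
\end{lem}

\begin{proof}
Fix $x\in\Zd\setminus\{0\}$ and let $N=\lceil C_1\xi(q)^2\,n\,m_q(x)\rceil$. If $C_1$ is a large constant, the bound \eqref{eq:long} at parameter $q$ is at most $Ce^{-2nm_q(x)}$, which is $o(\tau_q(nx))$ as $n\to\infty$. So for large $n$, with $\prob_q$-probability at least $\tau_q(nx)/2$, the vertices $0$ and $nx$ are joined by an open path of at most $N$ edges. By \eqref{eq:thin},
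\[\tau_p(nx)\ge\tfrac12(p/q)^N\tau_q(nx).\]
Taking logarithms and letting $n\to\infty$ gives $m_p(x)\le\big(1+C_1\xi(q)^2\log(q/p)\big)m_q(x)$. This extends to $x\in\Rd$ by homogeneity and continuity.
\end{proof}

The second estimate turns a bound on $\chi_p(\lambda)$ into a pointwise bound. A similar absorption argument appears in \cite[Lemma 2.2]{BGP26}.

\begin{lem}\label{lem:point}
For all $\lambda\in W_p$ and $x\in\Zd$,
\[\tau(x)e^{\lambda\cdot x}\le C\big(g(x)+\xi^{-d}\chi_p(\lambda)\big).\]
\end{lem}

\begin{proof}
We may assume $\chi_p(\lambda)<\infty$. Put $f(x)=\tau(x)e^{\lambda\cdot x}$ and $w=g+\xi^{-d}\chi_p(\lambda)$. The number $A=\sup f/w$ is finite, because $f\le\chi_p(\lambda)$. Apply \eqref{eq:sprinkle} with $(q',q)=(p_-,p)$, multiply by $e^{\lambda\cdot x}$, and use \eqref{eq:pminus}. This gives
\[f\le Cg+C\xi^{-2}\,g*f.\]

For $r\ge1$ we have $(g\mathbf 1_{B(r)})*g\le Cr^2g$. This is immediate outside $B(2r)$, and follows from \eqref{eq:conv} inside $B(2r)$. Hence $(g\mathbf 1_{B(r)})*w\le Cr^2w$. Splitting $g$ at radius $r=\theta\xi$, we get
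\[g*f\le CA\theta^2\xi^2w+(\theta\xi)^{2-d}\chi_p(\lambda)\le(CA\theta^2+\theta^{2-d})\,\xi^2w.\]
So $A\le C+C\theta^2A+C\theta^{2-d}$. Choosing a small constant $\theta$ shows that $A\le C$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:tilt}}

Fix $\eta$ and $\lambda$ as in the statement, and write $F(q)=\chi_q(\lambda)$.

\head{Step 1: a crude bound.} Let $p_+=p+c_1\eta\eps$. By Lemma \ref{lem:stable}, we can choose the constant $c_1\in(0,1/2)$ so that $m_p\le(1+\eta/2)m_{p_+}$. Then $\lambda\in(1-\eta/2)W_{p_+}$. Note also that $\xi(q)\asymp\xi$ for $q\in[p_-,p_+]$. By \eqref{eq:basic}, for all $q\le p_+$,
\begin{equation}\label{eq:crude}
\tau_q(x)e^{\lambda\cdot x}\le e^{-c\eta\|x\|/\xi},\qquad\text{and so}\qquad1\le F(q)\le\xi^{d+1}.
\end{equation}
The function $F$ is nondecreasing, and it is continuous on $[p_-,p_+]$ by dominated convergence. In Steps 2 and 3 we show that
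\begin{equation}\label{eq:diff}
F'(q)\ge cF(q)\min\{F(q),\xi^{9/4}\}
\end{equation}
at every $q\in(p,p_+)$ where $F$ is differentiable.

Fix such a $q$. By \eqref{eq:pminus} we have $F(p_-)\le C\xi^2$, so there is $q'\in[p_-,q]$ with
\[F(q')=\min\{F(q),\xi^{9/4}\}.\]
Put $f(x)=\tau_{q'}(x)e^{\lambda\cdot x}$. Since $\lambda\in W_{p_+}\subseteq W_{q'}$, Lemma \ref{lem:point} at parameter $q'$ gives
\begin{equation}\label{eq:fbound}
f\le C(g+\xi^{9/4-d}).
\end{equation}

\head{Step 2: extending the cluster.} Let $S$ be the cluster of $0$ under $\prob_q$, and let $\partial S$ be the set of vertices outside $S$ with a neighbor in $S$. Regarding $S$ as a fixed set, define
\[\psi(v)=\sum_y\tau_{q'}^{\Zd\setminus S}(v,y)\,e^{\lambda\cdot y}.\]
An edge from $S$ to $w\in\partial S$ is pivotal for $\{0\lra y\}$ whenever $w$ is joined to $y$ outside $S$. Given $S$, the edges outside $S$ have their original law. By Russo's formula, in the form of an inequality valid for every increasing event \cite[Section 2.4]{G99}, together with Fatou's lemma and $q'\le q$,
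\[F'(q)\ge\E_q\sum_{w\in\partial S}\psi(w).\]

Let $R$ be a large integer constant, to be chosen in Step 3, and let $z=R\ve_1$. Suppose $u\in S$ and $u+z\notin S$. Walk from $u+z$ to $u$ by unit steps, and let $w\in\partial S$ be the last vertex before the walk first enters $S$. By the FKG inequality, $\psi(w)\ge(q')^R\psi(u+z)$. Each $w$ arises from at most $R$ vertices $u$, and $\psi$ vanishes on $S$. Therefore
\[\sum_{w\in\partial S}\psi(w)\ge c(R)\sum_{u\in S}\psi(u+z).\]

By the BK inequality,
\[\tau_{q'}^{\Zd\setminus S}(v,y)\ge\tau_{q'}(y-v)-\sum_{b\in S}\tau_{q'}(b-v)\tau_{q'}(y-b).\]
Multiplying by $e^{\lambda\cdot y}$ and summing over $y$, we get
\[\psi(u+z)\ge e^{\lambda\cdot(u+z)}F(q')\,(1-Y)_+,\qquad\text{where }Y=\sum_{b\in S}f(b-u-z).\]
Let $\Q$ be the probability measure on pairs $(S,u)$ given by
\[\Q[H]=F(q)^{-1}\,\E_q\sum_{u\in S}e^{\lambda\cdot u}H(S,u).\]
Since $e^{\lambda\cdot z}\ge1/2$ for $p$ near $p_c$, we have shown that
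\begin{equation}\label{eq:toY}
F'(q)\ge c(R)\,F(q)F(q')\,\Q(Y\le1/2).
\end{equation}

\head{Step 3: the cluster is sparse near $u$.} Let $\theta\in(0,1)$ be a small constant. By \eqref{eq:fbound},
\begin{equation}\label{eq:Ysplit}
Y\le CY_1+C\theta^{2-d}\xi^{9/4-d}|S|,\qquad\text{where }Y_1=\sum_{w\in B(\theta\xi)}g(w)\mathbf 1_{\{u+z+w\in S\}}.
\end{equation}

Suppose that $u$ and $b$ both belong to $S$. Take an open path from $0$ to $u$, and an open path from $b$ stopped at the first vertex $a$ where it meets the first path. Separating the cases $a\in B(b;\xi)$ and $a\notin B(b;\xi)$, and using the BK inequality,
\[\prob_q(u,b\in S)\le\sum_{a\in B(b;\xi)}\tau_q(a)\tau_q(u-a)\tau_q(b-a)+\tau_q(u)\pi_q(\xi).\]
Take $b=u+z+w$ with $w\in B(\theta\xi)$. In the sum we then have $\|a-u\|\le3\xi$, so that $e^{\lambda\cdot u}\le Ce^{\lambda\cdot a}$. Multiplying by $e^{\lambda\cdot u}/F(q)$ and summing over $u$ gives
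\[\Q(u+z+w\in S)\le C(g*g)(z+w)+C\xi^{-2}.\]
By \eqref{eq:conv}, $\Q[Y_1]\le C(R^{6-d}+\theta^2)$. We now fix $R$ and $\theta$ so that, by Markov's inequality, the first term of \eqref{eq:Ysplit} is at most $1/4$ with $\Q$-probability at least $3/4$.

If $|S|\le\xi^{9/2}$, the second term of \eqref{eq:Ysplit} is at most $C\xi^{27/4-d}$, which tends to zero because $d\ge7$. Using \eqref{eq:crude} for $\|u\|>\xi^{5/4}$ and \eqref{eq:volume} for the remaining $u$,
\[\Q(|S|>\xi^{9/2})\le\sum_{\|u\|>\xi^{5/4}}e^{-c\|u\|/(\xi\ell)}+C\xi^{5d/4}e^{d\xi^{1/4}}e^{-c\xi^{1/2}}.\]
This also tends to zero as $p\nearrow p_c$. Hence $\Q(Y\le1/2)\ge1/2$, and \eqref{eq:diff} follows from \eqref{eq:toY}.

\head{Step 4: integration.} The increment of a nondecreasing function is at least the integral of its derivative. Let $p_0=(p+p_+)/2$. If $F(p_0)\ge\xi^{9/4}$, then \eqref{eq:diff} gives
\[\log F(p_+)\ge c\xi^{9/4}(p_+-p_0)\ge c\xi^{1/4}/\ell,\]
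contradicting \eqref{eq:crude}. So $F\le\xi^{9/4}$ on $[p,p_0]$, and there \eqref{eq:diff} says $(-1/F)'\ge c$. It follows that $1/F(p)\ge c(p_0-p)\ge c\eta\xi^{-2}$.\qed

\begin{proof}[Proof of Theorem \ref{thm:twopt}]
Choose $\lambda\in(1-\eta/2)W_p$ with $\lambda\cdot x=(1-\eta/2)m(x)$. By Lemma \ref{lem:point} and Proposition \ref{prop:tilt},
\[\tau(x)\le C\big(g(x)+\eta^{-1}\xi^{2-d}\big)e^{-(1-\eta/2)m(x)}.\]
Since $\jap{x}\le\xi(1+m(x))$, we have $\xi^{2-d}\le g(x)(1+m(x))^{d-2}\le C\eta^{2-d}g(x)e^{\eta m(x)/2}$. The theorem follows.
\end{proof}

\section{Lower bound for the time constant}\label{sec:lower}

In this section the weights are Bernoulli, and the edges of weight zero are the open ones.

\begin{prop}\label{prop:lower}
For Bernoulli weights, $\mu_p\ge m/(\kappa\ell+C\log\ell)$.
\end{prop}

We record the positions of the closed edges of a path up to a precision $r$. The two values of $\kappa$ come from two choices of $r$. For an integer $r\ge1$ and $z\in r\Zd$, let $Q_z=B(z;r+L)$, and put
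\[\Phi_r(\lambda)=\sum_{z\in r\Zd}\prob_p(Q_0\lra Q_z)\,e^{\lambda\cdot z}.\]
The term $z=0$ shows that $\Phi_r(\lambda)\ge1$.

\begin{lem}\label{lem:Phi}
Let $\lambda\in(1-1/\ell)W_p$. Then $\Phi_1(\lambda)\le C\ell\,\xi^2$ and $\Phi_{\lceil\xi\rceil}(\lambda)\le C\ell^9\xi^{d-6}$.
\end{lem}

\begin{proof}
A union bound gives $\Phi_1(\lambda)\le C\chi_p(\lambda)$, so the first claim follows from Proposition \ref{prop:tilt}.

Now let $r=\lceil\xi\rceil\ge2L$. The terms with $\|z\|\le12r$ contribute at most $C$. By \eqref{eq:basic}, we always have $\prob_p(Q_0\lra Q_z)\le C\xi^{2d}e^{-m(z)}$. So the terms with $m(z)>\ell^3$ contribute at most
\[C\xi^{2d}e^{-\ell^2/2}\sum_{z\in r\Zd}e^{-m(z)/(2\ell)}\le C\xi^{2d}\ell^de^{-\ell^2/2}\le C.\]

Consider one of the remaining $z$. Let $E_z$ be the event that some open path of at most $M$ edges starts in $B(5r)\cup B(z;5r)$ and ends at distance at least $r/2$ from its starting point, with $M$ as in \eqref{eq:M}. By \eqref{eq:short}, $\prob_p(E_z)\le C\xi^de^{-c\ell^4}$.

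Suppose that $E_z$ fails and that $\gamma$ is an open path from $Q_0$ to $Q_z$. The $M$ vertices of $\gamma$ which follow its first vertex outside $B(4r)$ exist and lie in $B(5r)\setminus B(3r)$. Following $\gamma$ backwards from $Q_z$, we similarly find $M$ vertices in $B(z;5r)\setminus B(z;3r)$. The first group lies on an initial segment of $\gamma$ contained in $B(5r)$, and the second on a final segment contained in the disjoint box $B(z;5r)$. So for each $u$ in the first group and $v$ in the second, the event
\[\{u\text{ has an arm to distance }r\}\circ\{u\lra v\}\circ\{v\text{ has an arm to distance }r\}\]
occurs. By the BK and Markov inequalities,
\[\prob_p(Q_0\lra Q_z)\le\frac{\pi_p(r)^2}{M^2}\sum_{u\in B(5r)}\ \sum_{v\in B(z;5r)}\tau(v-u)+C\xi^de^{-c\ell^4}.\]

Multiply by $e^{\lambda\cdot z}$ and sum over these $z$. The last term contributes at most $C\ell^{3d}e^{\ell^3}\xi^de^{-c\ell^4}\le C$. In the first term $e^{\lambda\cdot z}\le Ce^{\lambda\cdot(v-u)}$, and each $v$ occurs for boundedly many $z$. By \eqref{eq:arm} and Proposition \ref{prop:tilt}, its contribution is at most
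\[C\xi^{-4}\cdot\ell^8\xi^{-4}\cdot\xi^d\,\chi_p(\lambda)\le C\ell^9\xi^{d-6}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Fix $x\in\Zd\setminus\{0\}$, and choose $\lambda\in(1-1/\ell)W_p$ with $\lambda\cdot x=(1-1/\ell)m(x)$. By Lemma \ref{lem:Phi} there is $r$ with $\log\Phi_r(\lambda)\le\kappa\ell+C\log\ell$.

Let $y=nrx$. If $T(0,y)\le N$, some path from $0$ to $y$ has $j\le N$ closed edges. The $i$th of them has both endpoints in some box $Q_{z_i}$. The open segments of the path show that
\[\{Q_0\lra Q_{z_1}\}\circ\{Q_{z_1}\lra Q_{z_2}\}\circ\dots\circ\{Q_{z_j}\lra Q_y\}\]
occurs. Applying the BK inequality and summing over $j$ and the $z_i$,
\[\prob(T(0,y)\le N)\le(N+1)\,\Phi_r(\lambda)^{N+1}e^{-\lambda\cdot y}.\]
If $N=\lceil nr\beta\rceil$ with $\beta>\mu_p(x)$, the left side tends to $1$ as $n\to\infty$, by \eqref{eq:shape}. Hence $\mu_p(x)\log\Phi_r(\lambda)\ge(1-1/\ell)m(x)$. This proves the claim on $\Zd$, and therefore on $\Rd$.
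\end{proof}

\section{Proof of the upper bound in Theorem \ref{thm:main}}\label{sec:upper}

We work with geometric weights, and pass to general $G$ at the end of the section. Fix $\delta\in(0,p_c/2]$, and let $G_\delta$ give mass $\delta(1-\delta)^{j-1}$ to each integer $j\ge1$. Constants in this section may depend on $\delta$.

\begin{prop}\label{prop:upper}
For $G=G_\delta$, we have $\mu_p\le m/(\kappa\ell-C\log\ell)$.
\end{prop}

We first choose a random walk whose steps have $m$-length about $s$. We then show by a second moment argument that, if $s$ is slightly less than $\kappa\ell$, the set reached by time $n$ keeps pace with this walk.

\subsection{Choosing the steps}

For a finite set $D\ni0$, let $\cC_0$ be the set of vertices joined to $0$ by an open path in $D$. For $j\ge1$, let $\cC_j$ be the set of vertices joined to $\cC_0$ by an open path in $\Zd$ with at most $j$ edges. The next lemma is a variant of Hammersley's criterion \cite{H57}.

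\begin{lem}\label{lem:spheres}
If $\lambda$ lies on the boundary $\partial W_p$ of $W_p$, then for every finite $D\ni0$ and every $j\ge1$,
\[Z_j(\lambda):=\E_p\sum_{y\in\cC_j\setminus\cC_{j-1}}e^{\lambda\cdot y}\ge1.\]
\end{lem}

\begin{proof}
Suppose that $Z_j(\lambda)<1$. Since $Z_j$ is a finite sum of exponentials, $Z_j(\lambda')<1$ for some $\lambda'\notin W_p$. There is $x\in\Zd$ with $\lambda'\cdot x>m(x)$, and so $\chi_p(\lambda')=\infty$.

Let $\chi^{(N)}<\infty$ be the expected sum of $e^{\lambda'\cdot y}$ over the vertices $y$ joined to $0$ by an open path of at most $N$ edges. If such a $y$ is not in $\cC_{j-1}$, the part of the path after its last visit to $\cC_{j-1}$ joins $\cC_j\setminus\cC_{j-1}$ to $y$ outside $\cC_{j-1}$. The event $\{\cC_{j-1}=H,\ \cC_j=H'\}$ depends only on edges with an endpoint in $H$. Conditioning on it, we obtain
\[\chi^{(N)}\le\E_p\sum_{y\in\cC_{j-1}}e^{\lambda'\cdot y}+Z_j(\lambda')\,\chi^{(N)}.\]
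Thus $\chi^{(N)}$ is bounded in $N$, which contradicts $\chi_p(\lambda')=\infty$.
\end{proof}

\begin{lem}\label{lem:steps}
There is a constant $C$ such that, for every $\lambda\in\partial W_p$ and $s\in[\ell/2,2\ell]$, there is a probability distribution $\varphi$ on $\Zd$ with the following properties.
\begin{enumerate}
\item[(a)] If $\varphi(y)>0$, then $m(y)\le s+1$ and $\varphi(y)/\tau(y)\le\ell^C\xi^{-2}e^{m(y)}$.
\item[(b)] The mean $v$ of $\varphi$ satisfies $\lambda\cdot v\ge s-C\log\ell$.
\item[(c)] For every $j\ge1$, the $j$-fold convolution satisfies $\|\varphi^{*j}\|_\infty\le\ell^C\xi^{-d}j^{-d/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $D=\{y:m(y)\le s\}$ and let $\Sigma=\{y\in\Zd:|m(y)-s|\le1\}$. Summing Lemma \ref{lem:spheres} over $1\le j\le M$,
\begin{equation}\label{eq:summed}
\E_p\sum_{y\in\cC_M\setminus\cC_0}e^{\lambda\cdot y}\ge M.
\end{equation}
Every $y\in\cC_M\setminus\cC_0$ is joined by an open path of at most $M$ edges to some $w\in D$ which has a neighbor outside $D$. For such $w$ we have $s-1/2\le m(w)\le s$. If $y\notin\Sigma$, it follows that $\|y-w\|\ge\xi/(2d)$. By \eqref{eq:short}, the vertices $y\notin\Sigma$ contribute to \eqref{eq:summed} at most
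\[C|D|e^s\sum_{\|z\|\ge\xi/(2d)}\exp\Big(\frac{d\|z\|}{\xi}-\frac{c\ell^4\|z\|^2}{\xi^2}\Big)\le\xi^Ce^{-c\ell^4}\le1.\]
Therefore
\begin{equation}\label{eq:shell}
\sum_{y\in\Sigma}\tau(y)e^{\lambda\cdot y}\ge\tfrac12\,\xi^2\ell^{-4}.
\end{equation}
On the other hand, $\|y\|\ge\xi$ on $\Sigma$, so Theorem \ref{thm:twopt} with $\eta=2/\ell$ gives
\begin{equation}\label{eq:shellup}
\tau(y)e^{\lambda\cdot y}\le C\ell^{d-1}\xi^{2-d}e^{\lambda\cdot y-s}\le C\ell^{d-1}\xi^{2-d}\qquad\text{for }y\in\Sigma.
\end{equation}

Let
\[A=\{y\in\Sigma:\tau(y)e^{\lambda\cdot y}\ge\ell^{-d-5}\xi^{2-d}\}.\]
Since $|\Sigma|\le C\ell^d\xi^d$, the set $A$ carries at least half of the sum in \eqref{eq:shell}. By \eqref{eq:shellup}, $|A|\ge\ell^{-C}\xi^d$. For $y\in A$, the first inequality in \eqref{eq:shellup} and the bound $\lambda\cdot y\le m(y)$ give, respectively,
\begin{equation}\label{eq:onA}
\lambda\cdot y\ge s-C\log\ell,\qquad\tau(y)\ge\ell^{-C}\xi^{2-d}e^{-m(y)}.
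\end{equation}

Let $\varphi$ be the law of a step which is uniform on $B(c_0\xi)$ with probability $1/\ell$, and uniform on $A$ otherwise. Then $\varphi\le\ell^C\xi^{-d}$, so (a) follows from \eqref{eq:inside} and \eqref{eq:onA}. Steps of the first kind have mean zero, so (b) follows from \eqref{eq:onA}.

For (c), recall that a sum of $i\ge1$ independent uniform variables on $\{-r,\dots,r\}$ takes each value with probability at most $C/(r\sqrt i)$. Condition on the kinds of the first $j$ steps, and let $N_j$ be the number of the first kind. Apply the preceding fact to each coordinate if $N_j\ge1$, and use the bound on $|A|$ if $N_j=0$. This gives
\[\|\varphi^{*j}\|_\infty\le\ell^C\xi^{-d}\,\E(1+N_j)^{-d/2}.\]
Since $N_j$ is binomial with mean $j/\ell$, the expectation is at most $(2\ell/j)^{d/2}+e^{-j/(8\ell)}\le C(\ell/j)^{d/2}$.
\end{proof}

\subsection{Independent layers}

Let $\cB_n=\{y:T(0,y)\le n\}$ for integers $n\ge0$. These sets are almost surely finite, since $p<p_c$. Condition on $\cB_0,\dots,\cB_{n-1}$. Edges with no endpoint in $\cB_{n-1}$ keep their original law. An edge $\{u,w\}$ with $u\in\cB_{n-1}$ and $w\notin\cB_{n-1}$ is conditioned only to have weight larger than the nonnegative integer $n-1-T(0,u)$. By the memoryless property of $G_\delta$, its weight equals $n-T(0,u)$ with probability $\delta$, independently of the other edges. In that case we say that it \emph{fires}. The set $\cB_n\setminus\cB_{n-1}$ consists of the vertices joined, by edges of weight zero outside $\cB_{n-1}$, to the outer endpoint of a firing edge.

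The law of $(\cB_n)$ can therefore be realized as follows. Let $\omega_0,\omega_1,\dots$ be independent configurations with law $\prob_p$. Independently for each $n\ge1$, \emph{mark} every edge with probability $\rho=\delta/p$. Let $\cB_0$ be the cluster of $0$ in $\omega_0$. To form $\cB_n$, add to $\cB_{n-1}$ the endpoints of all $\omega_n$-open paths which start in $\cB_{n-1}$, have a marked first edge, and have all their other vertices outside $\cB_{n-1}$. We use this realization, and let $\mathcal F_n$ be generated by the configurations and marks up to time $n$.

For $u\in\cB_{n-1}$ and $y\in\Zd$ we define a variable $X_n(u,y)$. It is $0$ if $u$ and $y$ are not connected in $\omega_n$. Otherwise let $\gamma_n(u,y)$ be the first $\omega_n$-open path from $u$ to $y$ in a fixed enumeration, and set
\[X_n(u,y)=\begin{cases}
1&\text{if }y\in\cB_{n-1},\\
\rho^{-1}\mathbf 1\{\text{the last edge by which $\gamma_n(u,y)$ leaves $\cB_{n-1}$ is marked}\}&\text{if }y\notin\cB_{n-1}.
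\end{cases}\]
Note that $X_n(u,y)>0$ implies $y\in\cB_n$. Define also the diagram
\[\sD(x_1,x_2;x_3,x_4)=\sum_{a,b}\tau(a-x_1)\tau(a-x_2)\tau(b-a)\tau(x_3-b)\tau(x_4-b).\]

\begin{lem}\label{lem:moments}
For $u,u'\in\cB_{n-1}$ and $y,y'\in\Zd$, we have $\E[X_n(u,y)\mid\mathcal F_{n-1}]=\tau(y-u)$ and
\begin{multline*}
\E[X_n(u,y)X_n(u',y')\mid\mathcal F_{n-1}]\\
\le\tau(y-u)\tau(y'-u')+\rho^{-1}\big(\sD(u,u';y,y')+\sD(u,y';y,u')\big).
\end{multline*}
\end{lem}

\begin{proof}
Averaging $X_n(u,y)$ over the marks gives the indicator that $u\lra y$ in $\omega_n$. This proves the first claim.

For the second, suppose that $\gamma=\gamma_n(u,y)$ and $\gamma'=\gamma_n(u',y')$ both exist. If they are edge-disjoint, the average of the product over the marks is $1$. By the BK inequality, this case has probability at most $\tau(y-u)\tau(y'-u')$.

If they share an edge, the average is at most $\rho^{-1}$. Let $a'$ and $b'$ be the first and last vertices of $\gamma'$ which lie on $\gamma$. They cut $\gamma$ into three segments. These segments, together with the segments of $\gamma'$ from $u'$ to $a'$ and from $b'$ to $y'$, are edge-disjoint. By the BK inequality, the probability of this configuration is at most $\sD(u,u';y,y')$ when $a'$ precedes $b'$ on $\gamma$, and at most $\sD(u,y';y,u')$ for the opposite order.
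\end{proof}

\subsection{Bounding the second moment}

Fix $\lambda\in\partial W_p$ and $s\in[\ell/2,2\ell]$, and take $\varphi$ from Lemma \ref{lem:steps}. Define random measures on $\Zd$ by letting $\nu_0$ be the unit mass at $0$, and
\[\nu_n(y)=\sum_{u\in\cB_{n-1}}\nu_{n-1}(u)\,\frac{\varphi(y-u)}{\tau(y-u)}\,X_n(u,y).\]
By induction, $\nu_n$ is supported in $\cB_n$ and $\E\nu_n=\varphi^{*n}$.

\begin{lem}\label{lem:second}
There is a constant $C_1$ such that, if $s=\kappa\ell-C_1\log\ell$, then $\sup_n\E[\nu_n(\Zd)^2]<\infty$.
\end{lem}

\begin{proof}
Until the last step, all constants are uniform in $s\in[\ell/2,2\ell]$.

\head{Step 1: a recursion.} Let $h_n(z)=\sum_y\E[\nu_n(y)\nu_n(y+z)]$, so that $\E[\nu_n(\Zd)^2]=\sum_zh_n(z)$. Let $\sigma(z)=\sum_y\varphi(y)\varphi(y+z)$, a symmetric probability distribution. By Lemma \ref{lem:moments},
\begin{equation}\label{eq:recursion}
h_n(z')\le\sum_zh_{n-1}(z)\big(\sigma(z'-z)+K(z,z')\big),
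\end{equation}
where
\[K(z,z')=\rho^{-1}\sum_y\frac{\varphi(y)}{\tau(y)}\,\frac{\varphi(y+z'-z)}{\tau(y+z'-z)}\,\big(\sD(0,z;y,y+z')+\sD(0,y+z';y,z)\big).\]

\head{Step 2: estimating $K$.} Put $\bar g(x)=g(x)e^{-\|x\|/(\xi\ell)}$ and $\bar k=\bar g*\bar g$. By \eqref{eq:conv} and the triangle inequality,
\begin{equation}\label{eq:bars}
\|\bar g\|_1\le C\ell^2\xi^2,\qquad\bar k(x)\le Ck(x)e^{-\|x\|/(\xi\ell)},\qquad\bar k*\bar g\le C\ell^2\xi^2k.
\end{equation}
Theorem \ref{thm:twopt} and \eqref{eq:basic} give
\[\tau(x)\le\ell^C\,\bar g(x)\,e^{-(1-3/\ell)m(x)}.\]
Both diagrams in $K$ contain the product $\tau(a)\tau(b-a)\tau(y-b)$. When $\varphi(y)>0$, the exponential factors from these three terms multiply to at most $e^{-(1-3/\ell)m(y)}\le Ce^{-m(y)}$. So each diagram is at most $\ell^Ce^{-m(y)}$ times the same diagram with $\tau$ replaced by $\bar g$. By Lemma \ref{lem:steps}(a), the product of the two ratios $\varphi/\tau$ is at most $\ell^C\xi^{-4}e^{m(y)+s}$. Now sum over $y$ without restriction, and then over $a$ with $w=b-a$ fixed. The result is
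\[K(z,z')\le\ell^C\xi^{-4}e^s\Big(\|\bar g\|_1\,\bar k(z)\bar k(z')+\sum_w\bar k(z-w)\,\bar g(w)\,\bar k(w+z')\Big).\]
For $V:\Zd\to[0,\infty)$, write $KV(z)=\sum_{z'}K(z,z')V(z')$. The last display and \eqref{eq:bars} imply
\begin{equation}\label{eq:KV}
KV\le\ell^C\xi^{-2}e^s\,\|\bar k*V\|_\infty\,k.
\end{equation}

\head{Step 3: a potential.} Let
\[U=k+\sum_{j\ge1}\sigma^{*j}*k,\qquad\text{so that}\qquad\sigma*U=U-k.\]
For any probability distribution $\zeta$ on $\Zd$, splitting $k$ at radius $\|\zeta\|_\infty^{-1/d}$ shows that $\zeta*k\le C\|\zeta\|_\infty^{(d-4)/d}$. Since $\|\sigma^{*j}\|_\infty\le\|\varphi^{*j}\|_\infty$, Lemma \ref{lem:steps}(c) gives
\[U-k\le\ell^C\xi^{4-d}\sum_{j\ge1}j^{-(d-4)/2}\le\ell^C\xi^{4-d}.\]
The series converges because $d>6$. Next, $k(x)$ and $k(x)e^{-\|x\|/(\xi\ell)}$ are both nonincreasing functions of $\|x\|$. By \eqref{eq:bars} and the rearrangement inequality,
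\[\|\bar k*k\|_\infty\le C\sum_x\jap{x}^{8-2d}e^{-\|x\|/(\xi\ell)}\le C\ell\,\xi^{\max\{8-d,0\}}=C\ell\,\xi^{2-\kappa}.\]
As $\|\bar k\|_1\le C\ell^4\xi^4$, the last two displays show that $\|\bar k*U\|_\infty\le\ell^C\xi^{2-\kappa}$. Hence, by \eqref{eq:KV},
\begin{equation}\label{eq:KU}
KU\le\ell^C\xi^{-\kappa}e^s\,k.
\end{equation}

\head{Step 4: conclusion.} Choose $C_1$ so large that $s=\kappa\ell-C_1\log\ell$ makes the right side of \eqref{eq:KU} at most $k/2$. This $s$ lies in $[\ell/2,2\ell]$ for $p$ near $p_c$. By \eqref{eq:KV} with $V=1$, there is a finite $\alpha$, depending on $p$, with $K1\le\alpha k$. The function $\Psi=1+2\alpha U$ then satisfies
\[\sigma*\Psi+K\Psi\le1+2\alpha(U-k)+\alpha k+\alpha k=\Psi.\]
By \eqref{eq:recursion}, $\sum_zh_n(z)\Psi(z)$ is nonincreasing in $n$. Since $\Psi\ge1$, we conclude that $\E[\nu_n(\Zd)^2]\le\Psi(0)<\infty$.
\end{proof}

\subsection{Conclusion of the argument}

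\begin{proof}[Proof of Proposition \ref{prop:upper}]
Fix $\lambda\in\partial W_p$, take $s$ as in Lemma \ref{lem:second}, and let $v$ be the mean of $\varphi$. For $\theta>0$, the law of large numbers gives
\[\E\,\nu_n(B(nv;\theta n))=\varphi^{*n}(B(nv;\theta n))\longrightarrow1.\]
By Lemma \ref{lem:second} and the Cauchy--Schwarz inequality, the probability that $\nu_n$ charges this box stays bounded away from zero as $n\to\infty$. On that event $\cB_n$ meets the box. Comparing with \eqref{eq:shape} and letting $\theta\searrow0$, we get $\mu_p(v)\le1$.

By Lemma \ref{lem:steps}(b), we have shown that
\[\max_{\mu_p(v)\le1}\lambda\cdot v\ge s':=\kappa\ell-C\log\ell\qquad\text{for every }\lambda\in\partial W_p.\]
For such $\lambda$ we also have $\max_{m(x)\le s'}\lambda\cdot x=s'$. Thus the support function of the convex body $\{\mu_p\le1\}$ dominates that of $\{m\le s'\}$. The first body therefore contains the second, which means that $\mu_p\le m/s'$.
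\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $t_0>0$ satisfy $G((0,t_0])>0$. Since $G$ has an exponential moment, there is $\delta\in(0,p_c/2]$ such that $G((jt_0,\infty))\le(1-\delta)^j$ for all integers $j\ge0$. So a variable of law $G$ is stochastically dominated by $t_0$ times a variable of law $G_\delta$. It is also at least $t_*$. Passage times are monotone and homogeneous in the weights, so Propositions \ref{prop:lower} and \ref{prop:upper} give
\[\frac{t_*\,m}{\kappa\ell+C\log\ell}\le\mu_p\le\frac{t_0\,m}{\kappa\ell-C(t_0)\log\ell}.\]
Letting $p\nearrow p_c$ and then $t_0\searrow t_*$ proves \eqref{eq:main1}. If $G$ has an atom at $t_*$, we may take $t_0=t_*$, and this gives \eqref{eq:main2}.
\end{proof}

\section{The limit shape}\label{sec:round}

By Theorem \ref{thm:main}, it suffices to show that $\xi m_p$ converges to the Euclidean norm. Equivalently, the convex bodies $\xi W_p$ should converge to the Euclidean unit ball. We identify any subsequential limit with the domain of the Laplace transform of a rotation invariant measure.

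\begin{proof}[Proof of Theorem \ref{thm:round}]
Let $P_p$ be the probability measure on $\Rd$ giving mass $\tau(x)/\chi$ to $x/\xi$. These measures are tight, by \eqref{eq:HMS} and $\chi\asymp\xi^2$. By \eqref{eq:basic}, the bodies $\xi W_p$ lie between two fixed balls centered at $0$. So any sequence $p\nearrow p_c$ has a subsequence along which $P_p\to P$ weakly and $\xi W_p\to W$, where $W$ is a convex body with $0$ in its interior.

We first check that $P$ is rotation invariant. Write $\widehat f(\theta)=\sum_xf(x)e^{i\theta\cdot x}$. By Definition \ref{def:lace}, $\widehat\Pi_p(0)=\chi/(1+p\widehat J(0)\chi)\ge c$. The moment bound and the symmetry of $\Pi_p$ then give, for small $\theta\in\Rd$ and uniformly in $p$,
\[\frac1{\widehat\tau_p(\theta)}=\frac1{\widehat\Pi_p(\theta)}-p\widehat J(\theta)=\frac1\chi+b_p\|\theta\|_2^2+O(\|\theta\|_2^{5/2}),\]
with $b_p$ bounded. For fixed $\theta$, the reciprocal of the characteristic function of $P_p$ is therefore $1+\chi\xi^{-2}b_p\|\theta\|_2^2+o(1)$. So the characteristic function of $P$ is radial. It follows that the convex set
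\[\mathcal D=\Big\{\lambda\in\Rd:\int e^{\lambda\cdot x}\,P(dx)<\infty\Big\}\]
is rotation invariant.

If $\lambda$ is in the interior of $W$, then $\lambda/\xi\in(1-\eta)W_p$ for some fixed $\eta>0$ and all $p$ far enough along the subsequence. Proposition \ref{prop:tilt} gives $\int e^{\lambda\cdot x}P_p(dx)\le C/\eta$, and hence $\lambda\in\mathcal D$.

Now let $\lambda\in\partial W$, and choose $\lambda_p\in\partial W_p$ with $\xi\lambda_p\to\lambda$. Fix $A\ge1$, let $N=\lceil A\xi^2\rceil$, and let $E(y)$ be the event that $0$ is joined to $y$ by an open path of at most $N$ edges. Lemma \ref{lem:spheres} with $D=\{0\}$ gives
\[\sum_y\prob_p(E(y))\,e^{\lambda_p\cdot y}\ge A\xi^2,\]
while \eqref{eq:thin} and \eqref{eq:pminus} give
\[\sum_y\prob_p(E(y))\,e^{2\lambda_p\cdot y}\le(p/p_-)^N\chi_{p_-}(2\lambda_p)\le C(A)\,\xi^2.\]
Since $\min\{t,H\}\ge t-t^2/H$ for $t,H>0$, it follows that
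\[\sum_y\tau(y)\min\{e^{\lambda_p\cdot y},H\}\ge\big(A-C(A)/H\big)\xi^2.\]
Take $H=2C(A)$, divide by $\chi$, and pass to the limit along the subsequence. We find that $\int e^{\lambda\cdot x}P(dx)\ge cA$. As $A$ was arbitrary, $\lambda\notin\mathcal D$.

The convex set $\mathcal D$ contains the interior of $W$ and no point of $\partial W$, so it equals the interior of $W$. Thus $W$ is a Euclidean ball. Its radius is $1$, because $\max_{\lambda\in\xi W_p}\lambda\cdot\ve_1=\xi m_p(\ve_1)=1$. All subsequential limits agree, and the theorem follows.
\end{proof}

\end{document}
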